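# Weyl's principle for sets of positive reach and for convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weyl proved that the curvature measures of a smooth submanifold of Euclidean space depend only on its inner metric. Fu, Pokorný and Rataj asked whether this extends to WDC sets, and noted that it is unknown even for sets of positive reach and for boundaries of convex sets. We settle these two cases, locally, in all dimensions, and with no regularity assumption on the isometry. For general WDC sets we prove the principle for isometries that are DC together with their inverses.

## 1. Introduction

### The problem and previous results

Federer [Fe59] attached curvature measures $C_0(A,\cdot),\dots,C_n(A,\cdot)$ to every set $A\subset\mathbb R^n$ of positive reach. For compact $A$, their total masses are the intrinsic volumes $V_k(A)$. We put $C_k=0$ for $k>n$. Pokorný and Rataj [PR] extended these measures to *WDC sets*, the weakly regular sublevel sets of differences of convex (DC) functions. This class also contains all convex hypersurfaces.

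The definitions use the embedding. *Weyl's principle* says that the measures nevertheless depend only on the lengths of curves in $A$. It is known in the following cases:

- smooth submanifolds (Weyl [We]);
- convex surfaces in $\mathbb R^3$ (Alexandrov [Al]);
- piecewise flat spaces (see Cheeger, Müller and Schrader [CMS]);
- subanalytic and other tame sets, with isometries in the same category (Fu [Fu94], Bröcker and Kuppe [BK]).

For isometries between entire closed convex hypersurfaces there are also the rigidity theorems of Pogorelov, Sen'kin and Borisenko (see [Bo]). These do not apply to open pieces, which may bend.

In [FPR, §5], Fu, Pokorný and Rataj ask of Weyl's principle:

> "Does it hold also for general WDC sets? This is not known even in the semiconvex case, nor for the case of boundaries of convex sets."

Their semiconvex sets are the sets of positive reach. I know of no later solution of either case.

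### Results

An *intrinsic isometry* is a homeomorphism between subsets of Euclidean spaces that preserves the length of every curve.

Let $\mathcal S$ be the class of closed subsets of Euclidean spaces that coincide, near each of their points, with either

- **(a)** a set of positive reach, or
- **(b)** the graph over a hyperplane of a semiconvex function $g$, meaning that $g+C|x|^2$ is convex for some $C$.

The boundary of every closed convex set belongs to $\mathcal S$. For connected sets in $\mathcal S$, intrinsic isometries are exactly the isometries of the inner metrics.

**Theorem 1.** *Let $A\subset\mathbb R^n$ and $B\subset\mathbb R^m$ belong to $\mathcal S$. Let $f:U\to V$ be an intrinsic isometry between relatively open subsets $U\subset A$ and $V\subset B$. Then*
$$C_k(A,E)=C_k(B,f(E))$$
*for every $k\ge0$ and every Borel set $E$ relatively compact in $U$.*

This follows at once from the next two theorems. Call a closed set *locally WDC* if it coincides with a compact WDC set near each of its points. Call a map on a subset of $\mathbb R^n$ *DC* if it is locally the restriction of a map on $\mathbb R^n$ with DC components.

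**Theorem 2.** *The conclusion of Theorem 1 holds for arbitrary locally WDC sets $A,B$, provided that $f$ and $f^{-1}$ are DC.*

**Theorem 3.** *Sets in $\mathcal S$ are locally WDC. Every intrinsic isometry between relatively open subsets of sets in $\mathcal S$ is DC.*

I do not know whether every intrinsic isometry between general WDC sets is DC. Isometries that fail to be DC, if any exist, are the only part of the question of [FPR] left open here. Section 6 gives consequences for tube volumes, convex bodies and Gromov–Hausdorff limits.

### The method

The method has a parallel in Rataj's computation [Ra] of the mean Euler characteristic of an anisotropic Gaussian excursion set in a window of positive reach. He separates the two ingredients. The window enters through a fixed flag measure on its normal bundle (see also [HRW]). The covariance $Q$ of the gradient enters only through a Gaussian weight and the minors $Q[T]$, the determinants of the compressions of $Q$ to subspaces $T$.

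The same separation describes the curvature measures of all linear images of a set $G\subset\mathbb R^d$ of positive reach. In the notation of [Ra], for $k<d$,
$$C_k(Q^{1/2}G,Q^{1/2}E)=\frac{c_{d,k}}{\sqrt{\det Q}}\int_{\operatorname{nor}G}\mathbf 1_E(x)\sum_{|I|=d-1-k}\frac{K_I\;Q[B_{I^c}]}{(u\cdot Q^{-1}u)^{(d-k)/2}}\,d\mathcal H^{d-1}(x,u).$$
Thus one can differentiate in $Q$ without differentiating the singular set. We use this formula only in its current-theoretic form (3), proved below.

We take for $G$ the *graph of the isometry*, and let $Q=\operatorname{diag}(s^2I_n,t^2I_m)$, as in Gaussian interpolation. The heat equation shows that the curvature measures do not change while $s^2+t^2$ is fixed. Letting $t$ or $s$ tend to zero recovers $A$ or $B$.

The variation formula is of Schläfli type; compare Bernig [Be] for subanalytic sets. The proof of Theorem 3 uses a version of Liberman's lemma [Li]. A related DC property of distance functions on convex surfaces was proved by Rataj and Zajíček [RZ].

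## 2. Normal cycles

We use currents as in [Fe69]. Points of $\mathbb R^d\times\mathbb R^d$ are written $(x,\xi)$. Put
$$\pi(x,\xi)=x,\qquad \nu(x,\xi)=(x,\xi/|\xi|),\qquad \alpha=\xi\cdot dx.$$
A rectifiable $d$-current is *Lagrangian* if $d\alpha$ vanishes on almost all its tangent planes. The Clarke differential of $F$ is denoted $\partial F$.

An *aura* for a compact set $A\subset\mathbb R^d$ is a DC function $F\ge0$ with $A=F^{-1}(0)$, for which there are an open set $O\supset A$ and $\varepsilon>0$ such that
$$|\xi|\ge\varepsilon\quad\text{whenever }x\in O\setminus A,\ \xi\in\partial F(x).\tag{1}$$
The compact WDC sets are those that have an aura. They include the compact sets of positive reach, by a theorem of Kleinjohann and Bangert (see [FPR, §2]).

We use two published facts, from [Fu89], [Fu94], [PR] and [FPR, §2].

**Fact A.** For each DC function $F$ on $\mathbb R^d$ there is a unique locally integral Lagrangian $d$-cycle $\mathbb D(F)$, of finite mass over compact subsets of $\mathbb R^d$, such that
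$$\mathbb D(F)(h\,dx_1\wedge\dots\wedge dx_d)=\int h(x,\nabla F(x))\,dx\qquad(h\in C_c^\infty(\mathbb R^{2d})).$$
It is supported in the graph of $\partial F$. For smooth $F$ it is the graph of $\nabla F$.

**Fact B.** If $F$ is an aura for $A$, the *normal cycle*
$$N(A)=\nu_\#\partial\big(\mathbb D(F)\llcorner\pi^{-1}A\big)$$
is an integral cycle independent of $F$. If two compact WDC sets agree in an open set, their normal cycles agree over that set.

Let $\Lambda_A$ be the sum of $[A]\times\{0\}$ and the image of $(0,\infty)\times N(A)$ under $(r,x,u)\mapsto(x,ru)$. Here $[A]$ is integration of $d$-forms over $A$. In polar coordinates, the usual definition of the curvature measures reads
$$\Lambda_A\Big(\mathbf 1_{E\times\{|\xi|\le\rho\}}\bigwedge_{i=1}^d(d\xi_i+z\,dx_i)\Big)=\sum_{k=0}^d z^k\,\omega_{d-k}\,\rho^{d-k}\,C_k(A,E),\tag{2}$$
where $\omega_j$ is the volume of the unit $j$-ball. For sets of positive reach, $z=1$ and small $\rho$, this is Federer's Steiner formula. By Fact B the measures are also defined for locally WDC sets. We write $C_k(A,\varphi)$ for the integral of a function $\varphi$.

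The next three lemmas are standard in substance. We prove them in the form we need.

**Lemma 4.** *Let $F_j=F_j^+-F_j^-$, where $F_j^\pm$ are convex and converge locally uniformly to $F^\pm$. Then $\mathbb D(F_j)\to\mathbb D(F^+-F^-)$ weakly, with uniformly bounded mass over compact sets.*

*Proof.* The mass bound follows the idea of [PR]. Suppose first that $F_j^\pm$ are smooth. Each minor of $\nabla^2(F_j^++tF_j^-)$ is a polynomial in $t$ of degree at most $d$. Its value at $t=-1$ is therefore a fixed linear combination of its values at $t=0,\dots,d$.

For these $t$ the function is convex. Its gradient graph is then a 1-Lipschitz graph over the diagonal, so its area over a ball is bounded in terms of the radius and the Lipschitz constant. This bounds the mass of $\mathbb D(F_j)$ over compact sets.

The gradients of $F_j^\pm$ converge almost everywhere and are locally uniformly bounded. By the Federer–Fleming compactness theorem and the uniqueness in Fact A, the currents converge as claimed.

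Applying the smooth case to mollifications extends the mass bound to nonsmooth functions. The same compactness argument then proves the general case. ∎

**Lemma 5.** *If $F$ is an aura satisfying (1), then $\Lambda_A=\mathbb D(F)$ on $O\times\{|\xi|<\varepsilon\}$. Moreover, $\Lambda_A$ is a Lagrangian cycle, and $\alpha$ vanishes on almost all its tangent planes.*

*Proof.* Write $D=\mathbb D(F)$ and $T=D\llcorner\pi^{-1}A$. By (1), $T=D$ on $O\times\{|\xi|<\varepsilon\}$. Hence $T$ has no boundary in $\{|\xi|<\varepsilon\}$.

For smooth $F$ we have $D\llcorner\alpha=-\partial(D\llcorner(F\circ\pi))$. By Lemma 4 this holds for DC functions too. Slicing gives
$$D\llcorner\alpha=\int_0^\infty\langle D,F\circ\pi,t\rangle\,dt.$$
The right side is carried by $\{F>0\}$, so $T\llcorner\alpha=0$.

A Lagrangian plane on which $\alpha$ vanishes contains the radial vector $(0,\xi)$. So $T$ is tangent to the radial field. By the homotopy formula, in $\{0<|\xi|<\varepsilon\}$ it is the cone over $N'=\nu_\#\langle T,|\xi|,r\rangle$, for almost any $r\in(0,\varepsilon)$.

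Radial tangency also gives $\nu_\#(T\llcorner\{|\xi|>r\})=0$. Taking boundaries, we get $N'=\nu_\#\partial T=N(A)$.

Finally, $T\llcorner\{\xi=0\}=[A]\times\{0\}$ by Fact A, since $\nabla F=0$ almost everywhere on $A$. This proves the first assertion. The others follow by dilation in $\xi$. ∎

For a positive definite matrix $Q$, let $\gamma_Q(\xi)$ be the centred Gaussian density with covariance $Q$, and put
$$\Omega_Q=\bigwedge_{i=1}^d\big(d\xi_i+z\,(Q\,dx)_i\big).$$
The mass of $\Lambda_A$ in $\{|\xi|\le R\}$ is $O(R^d)$. We may therefore integrate forms with Gaussian decay, differentiate them in parameters under the integral, and apply Stokes' theorem to them.

**Lemma 6.** *Let $A\subset\mathbb R^d$ be a compact WDC set.*

*(i) If $\det L>0$ and $Q=L^TL$, then $LA$ is WDC, and for continuous $\varphi$,*
$$\sum_k\Big(\frac z{\sqrt{2\pi}}\Big)^kC_k(LA,\varphi\circ L^{-1})=\Lambda_A\big(\varphi(x)\,\gamma_Q\,\Omega_Q\big).\tag{3}$$

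*(ii) The sets $A$, $A\times\{0\}$ and $\{0\}\times A$ have the same curvature measures.*

*(iii) In Lemma 4, suppose that $F_j$ and $F^+-F^-$ are auras for $A_j$ and $A$, with the same $O$ and $\varepsilon$. Suppose also that all $A_j$ lie in one compact subset of $O$. Then $C_k(A_j,\varphi)\to C_k(A,\varphi)$ for every continuous $\varphi$.*

*Proof.* (i) For $L=I$, integrate (2) against the radial Gaussian density.

In general, $F\circ L^{-1}$ is an aura for $LA$. The cycle $\mathbb D(F\circ L^{-1})$ is the image of $\mathbb D(F)$ under $(x,\xi)\mapsto(Lx,L^{-T}\xi)$. By Lemma 5 and dilation, this map sends $\Lambda_A$ to $\Lambda_{LA}$. It pulls $\gamma_I\Omega_I$ back to $\gamma_Q\Omega_Q$.

(ii) The function $F(x)+|y|$ is an aura for $A\times\{0\}\subset\mathbb R^{d+m}$. By smooth approximation, its cycle is $\mathbb D(F)\times\mathbb D(|\cdot|)$, with the coordinates reordered. Hence $\Lambda_{A\times\{0\}}=\Lambda_A\times(\{0\}\times\mathbb R^m)$. Now apply (3) with $Q=I$; the second factor contributes $1$. The same argument applies to $\{0\}\times A$.

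(iii) We may assume that $\varphi$ has compact support in $O$. Fix a smooth function $\chi\ge0$ that equals $1$ near $0$ and is supported in $[0,\varepsilon)$. By (2) and Lemma 5, $C_k(A_j,\varphi)$ is a fixed multiple of the coefficient of $z^k$ in $\mathbb D(F_j)(\varphi\,\chi(|\xi|)\,\Omega_I)$. Apply Lemma 4. ∎

## 3. Varying the covariance

Throughout this section, $G\subset\mathbb R^d$ is a compact WDC set, $d\ge2$, the set $W\subset\mathbb R^d$ is open, and $J$ is a symmetric matrix. We assume that
$$c'\cdot Jc'=0\ \text{ almost everywhere, for every Lipschitz curve }c\text{ in }G\cap W.\tag{4}$$

**Lemma 7.** *For almost every tangent plane $P$ of $\Lambda_G$ over $W$, the bilinear form $J$ vanishes on $\pi(P)$.*

*Proof.* Fix a linear map $\ell:\mathbb R^{2d}\to\mathbb R^{d-1}$. For almost every $y$, the slice $\langle\Lambda_G,\ell,y\rangle$ is a locally integral 1-cycle supported in $G\times\mathbb R^d$. Its tangent lines are $P\cap\ker\ell$ [Fe69, 4.3.8].

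Locally, this slice is a countable sum of Lipschitz curves with no cancellation of mass [Fe69, 4.2.25]. These curves lie in $G\times\mathbb R^d$, so (4) applies to their projections over $W$.

By the coarea formula, the quadratic form $J$ therefore vanishes on $\pi(P\cap\ker\ell)$ at almost every point over $W$ where $\ell|_P$ is onto. This holds simultaneously for all rational $\ell$. The resulting lines $P\cap\ker\ell$ are dense among the lines of $P$. Continuity and polarization finish the proof. ∎

**Proposition 8.** *For $\varphi\in C_c^\infty(W)$, the quantity $\Lambda_G(\varphi\,\gamma_Q\Omega_Q)$ is constant along every segment $Q=Q_0+tJ$ of positive definite matrices.*

*Proof.* Write $\gamma=\gamma_Q$, $\Omega=\Omega_Q$ and $w=d\xi+zQ\,dx$. A dot denotes $\partial/\partial t$. Subscripts on $\gamma$ denote $\xi$-derivatives, and subscripts on $\varphi$ denote $x$-derivatives. Repeated indices are summed.

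Let $\iota_i$ be contraction with $\partial/\partial\xi_i$. Put
$$\Omega_i=\iota_i\Omega,\qquad\Omega_{jk}=\iota_j\iota_k\Omega,\qquad\Theta=J_{ij}\,dx_i\wedge\Omega_j.$$
These forms have constant coefficients, and
$$w_l\wedge\Omega_i=\delta_{li}\Omega,\qquad w_l\wedge\Omega_{jk}=\delta_{lj}\Omega_k-\delta_{lk}\Omega_j,\qquad\dot\Omega=z\Theta.\tag{5}$$
Write $\equiv$ for equality on almost all tangent planes of $\Lambda_G$ over $W$. By Lemma 5, $\alpha\equiv0$.

*Step 1: three pointwise identities.* We claim that
$$dx_i\wedge\Omega_k\equiv dx_k\wedge\Omega_i,\qquad\Theta\equiv0,\qquad J_{ij}\,dx_l\wedge dx_i\wedge\Omega_{jk}\equiv0.\tag{6}$$

Parametrize a tangent plane $P$ by an injective linear map $v\mapsto(Xv,Yv)$, $v\in\mathbb R^d$. Since $P$ is Lagrangian, $X^TY$ is symmetric.

The polynomial $z\mapsto\det(Y+zQX)$ is not zero. Indeed, suppose $(Y+\sqrt{-1}\,QX)v=0$ for a complex vector $v$. Pairing with $\overline{Xv}$ and taking imaginary parts gives $Xv=0$. Then $Yv=0$, so $v=0$.

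The identities (6) are polynomial in $z$. So we may assume that $z$ is real and that $M=Y+zQX$ is invertible. On $P$ we then have $dx=Sw$, where $S=XM^{-1}$.

The matrix $S$ is symmetric, because $M^TSM=Y^TX+zX^TQX$ is symmetric. Its range is $\pi(P)$. Lemma 7 gives $SJS=0$ and, after diagonalizing $S$, also $\operatorname{tr}(JS)=0$. By (5), on $P$,
$$dx_i\wedge\Omega_k=S_{ik}\Omega,\qquad\Theta=\operatorname{tr}(JS)\,\Omega,$$
$$J_{ij}\,dx_l\wedge dx_i\wedge\Omega_{jk}=\big(\operatorname{tr}(JS)S_{lk}-(SJS)_{lk}\big)\Omega.$$
This proves (6).

*Step 2: the heat equation.* The Gaussian density satisfies $\dot\gamma=\frac12J_{ij}\gamma_{ij}$ and $Q\nabla\gamma=-\xi\gamma$. Substituting $d\xi=w-zQ\,dx$ gives
$$d\gamma=\gamma_lw_l+z\gamma\,\alpha,\qquad d\gamma_j=\gamma_{jl}w_l+z\gamma\,dx_j+z\gamma_j\,\alpha.$$
Put $\sigma=J_{ij}\gamma_j\Omega_i$. By (5) and (6),
$$d\sigma\equiv J_{ij}\gamma_{ij}\Omega+z\gamma\Theta\equiv2\,\partial_t(\gamma\Omega).\tag{7}$$

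*Step 3: localization.* Put $\tau=\gamma\,J_{ij}\varphi_k\,dx_i\wedge\Omega_{jk}$. In $d\tau$, the terms containing second derivatives of $\varphi$ vanish by the third identity in (6). Using (5) and the other two identities, we obtain
$$\begin{aligned}
d\tau&\equiv J_{ij}\varphi_k\gamma_l\;w_l\wedge dx_i\wedge\Omega_{jk}\\
&=-J_{ij}\varphi_k\gamma_j\,dx_i\wedge\Omega_k+\varphi_k\gamma_k\,\Theta\\
&\equiv-J_{ij}\varphi_k\gamma_j\,dx_k\wedge\Omega_i=-d\varphi\wedge\sigma.
\end{aligned}$$
Together with (7), this gives
$$2\,\partial_t(\varphi\gamma\Omega)\equiv d(\varphi\sigma+\tau).$$
Since $\Lambda_G$ is a cycle, it vanishes on the right side. ∎

## 4. Proof of Theorem 2

**Lemma 9.** *Let $A\subset\mathbb R^n$ be a compact WDC set and let $f:\mathbb R^n\to\mathbb R^m$ be DC. For $0\le s\le1$, the set $G_s=\{(x,sf(x)):x\in A\}$ is WDC. For every continuous $\varphi$ on $A$,*
$$\lim_{s\to0}\int\varphi(x)\,C_k(G_s,d(x,y))=C_k(A,\varphi).$$

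*Proof.* Let $F$ be an aura for $A$ satisfying (1), with $O$ bounded. Choose $\delta>0$ with $\delta\operatorname{Lip}(f|_O)\le\varepsilon/2$, and put
$$F_s(x,y)=F(x)+\delta\,|y-sf(x)|.$$
Its zero set is $G_s$. If $x\in O\setminus A$, every element of $\partial F_s(x,y)$ has $x$-component of norm at least $\varepsilon/2$. If $y\ne sf(x)$, its $y$-component has norm $\delta$. So (1) holds on $O\times\mathbb R^m$ with the constant $\min(\delta,\varepsilon/2)$, for all $s\in[0,1]$.

Write $f_i=f_i^+-f_i^-$ with $f_i^\pm$ convex, and let $\Phi=\sum_i(f_i^++f_i^-)$. Then
$$|y-sf(x)|+\Phi(x)=\sup_{|\eta|\le1}\Big(\eta\cdot y+\sum_i\big[(1-s\eta_i)f_i^+(x)+(1+s\eta_i)f_i^-(x)\big]\Big)$$
is convex. Hence $F_s$ is a difference of convex functions that converge locally uniformly as $s\to0$. Apply Lemma 6(iii) and (ii). ∎

*Proof of Theorem 2.* The assertion is local. After shrinking $U$ around a given point, and shrinking $V$ accordingly, we may choose:

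- compact WDC sets $A',B'$ and open sets $W_1,W_2$ with
$$A\cap W_1=A'\cap W_1=U,\qquad B\cap W_2=B'\cap W_2=V;$$
- DC maps $\tilde f:\mathbb R^n\to\mathbb R^m$ and $\tilde g:\mathbb R^m\to\mathbb R^n$ extending $f$ and $f^{-1}$.

By Lemma 9, the sets
$$G=\{(x,\tilde f(x)):x\in A'\},\qquad G'=\{(\tilde g(y),y):y\in B'\}$$
are compact and WDC. In $W=W_1\times W_2$, both coincide with the graph of $f$.

For $s,t>0$ let $L_{s,t}=\operatorname{diag}(sI_n,tI_m)$. Define a signed measure on $U$ by
$$\mu_k^{s,t}(E)=C_k\big(L_{s,t}G,\ \{(sx,tf(x)):x\in E\}\big).$$
By Fact B, we may replace $G$ by $G'$ in this definition.

Let $J=\operatorname{diag}(I_n,-I_m)$. A Lipschitz curve in $G\cap W$ has the form $(c,f\circ c)$. Since $f$ preserves the lengths of all subarcs, $|c'|=|(f\circ c)'|$ almost everywhere. Thus (4) holds.

The matrices $L_{1,s}^2$ and $L_{s,1}^2$ differ by $(1-s^2)J$. Proposition 8 and (3) therefore give, on comparing coefficients of $z^k$,
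$$\mu_k^{1,s}=\mu_k^{s,1}\qquad(0<s\le1).$$

Integrate a function $\varphi\in C_c(U)$ and let $s\to0$. By Lemma 9 applied to $G$, the left side tends to $C_k(A,\varphi)$. By Lemma 9 applied to $G'$, with the two factors interchanged, the right side tends to $C_k(B,\varphi\circ f^{-1})$. ∎

## 5. Proof of Theorem 3

Let $A\subset\mathbb R^n$ belong to $\mathcal S$. We work near a point $a_0\in A$. We use three facts from [Fe59, 4.8 and 4.18].

- A closed set $H$ has reach at least $r$ if and only if
$$\operatorname{dist}(b-a,\operatorname{Tan}(H,a))\le\frac{|b-a|^2}{2r}\qquad(a,b\in H).\tag{8}$$
- In that case its tangent cones are convex.
- In that case the nearest point projection $p$ is $r/(r-\delta)$-Lipschitz on the $\delta$-neighbourhood of $H$, for $\delta<r$.

In case (a), $A$ agrees near $a_0$ with a set $H$ of reach at least $r>0$. In case (b), we may extend $g$ so that $g+C|x|^2$ is convex on all of $\mathbb R^{n-1}$. Its epigraph $H$ then has reach at least some $r>0$, by (8), and $A$ agrees with $\partial H$ near $a_0$.

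Points $a,b\in A$ near $a_0$ are joined in $A$ by a curve of length at most $K|a-b|$, for a constant $K$. To see this, project the segment in case (a), and lift a segment to the graph in case (b). By the Arzelà–Ascoli theorem, they are joined by a shortest path, which stays near $a_0$. We parametrize shortest paths by arclength.

It follows that an intrinsic isometry as in Theorem 3 is locally bi-Lipschitz and locally maps shortest paths to shortest paths.

Call a function $u$, defined near $a_0$ in $A$, *geodesically semiconvex* if it is Lipschitz and there is a constant $C$ such that $(u\circ c)''\ge-C$, as a distribution, for all shortest paths $c$ near $a_0$. Intrinsic isometries preserve this property.

### 5.1. Linear functions along shortest paths

In case (a), call every unit vector *admissible*. In case (b), call a unit vector $v$ *admissible* on a piece of $A$ if $a-\epsilon v\notin\operatorname{int}H$ for all $a$ in that piece and all $\epsilon>0$ below a fixed bound. Since $g$ is locally Lipschitz, all unit vectors close to the upward vertical are admissible near $a_0$. In both cases, the admissible vectors span $\mathbb R^n$.

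**Lemma 10.** *If $v$ is admissible along a shortest path $c$ near $a_0$, then $(v\cdot c)''\ge-1/r$.*

*Proof.* Let $h\ge0$ be smooth and vanish near the endpoints. For small $\epsilon>0$, the curve $p(c-\epsilon hv)$ lies in $A$ and has the same endpoints as $c$. Its speed is almost everywhere at most
$$\frac{|c'-\epsilon h'v|}{1-\epsilon h/r}=1+\epsilon\Big(\frac hr-h'\,v\cdot c'\Big)+O(\epsilon^2).$$
Since $c$ is shortest, $\int(h/r-h'\,v\cdot c')\ge0$. ∎

In particular, shortest paths have one-sided derivatives everywhere. In case (a) they are $C^{1,1}$, with $|c''|\le1/r$.

**Proposition 11.** *Every geodesically semiconvex function $u$ agrees near $a_0$ with the restriction of a DC function on $\mathbb R^n$.*

### 5.2. Proof of Proposition 11 in case (a)

Let $A'$ be the intersection of $A$ with a small closed ball about $a_0$. A shortest path $c$ between points of $A'$ stays within distance $r$ of $a_0$. Hence
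$$(|c-a_0|^2)''\ge2-2|c-a_0|/r\ge0,$$
so $c$ stays in $A'$. If $c$ runs from $a$ to $b$ and has length $\ell\le K|b-a|$, then
$$|b-a-\ell c'(0)|\le\ell^2/(2r).$$
By (8), $A'$ is a compact set of positive reach.

We check (8) for the closed set $H_u=\{(a,s):a\in A',\ s\ge u(a)\}$. Let $(a,s),(b,t)\in H_u$. The case $a=b$ is trivial. Otherwise take $c$ as above, and put $\lambda=(u\circ c)'(0+)$.

- If $s>u(a)$, the vector $(\ell c'(0),\,t-s)$ is tangent to $H_u$ at $(a,s)$.
- If $s=u(a)$, the vector $(\ell c'(0),\,\max\{t-s,\ell\lambda\})$ is tangent there, and $t-s\ge u(b)-u(a)\ge\ell\lambda-C\ell^2/2$.

In both cases, for a fixed constant $C_1$,
$$\operatorname{dist}\big((b-a,t-s),\operatorname{Tan}(H_u,(a,s))\big)\le C_1|b-a|^2.\tag{9}$$
So $H_u$ has positive reach, and its tangent cones are convex.

Let $L$ be a Lipschitz constant of $u$. The tangent cone at $(a,u(a))$ is disjoint from the open convex cone $\{(v,\beta):\beta<-L|v|\}$. Separating the two cones gives a vector $q_a$ with $|q_a|\le L$ such that $q_a\cdot v\le\beta$ on the tangent cone. By (9),
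$$u(b)\ge u(a)+q_a\cdot(b-a)-C_2|b-a|^2\qquad(a,b\in A').$$
Therefore
$$\tilde u(x)=\sup_{a\in A'}\big(u(a)+q_a\cdot(x-a)-C_2|x-a|^2\big)$$
equals $u$ on $A'$. The function $\tilde u+C_2|x|^2$ is finite and convex on $\mathbb R^n$. ∎

### 5.3. A removal lemma

**Lemma 12.** *Let $\psi$ be convex on an open ball $D\subset\mathbb R^N$, let $\eta>0$, and put $Z=\{x\in D:\operatorname{diam}\partial\psi(x)\ge\eta\}$. If $w$ is $L$-Lipschitz on $D$ and locally convex on $D\setminus Z$, then $w+(2L/\eta)\psi$ is convex on $D$.*

*Proof.* The set $Z$ is relatively closed, by upper semicontinuity of $\partial\psi$. We use the structure theory of BV maps [AFP, 3.76–3.78].

The map $\nabla\psi$ is locally BV. So $\mathcal H^{N-1}$-almost every point is either an approximate continuity point or an approximate jump point of $\nabla\psi$. The blow-ups of $\nabla\psi$ at $x$ converge almost everywhere to the gradient of the support function of $\partial\psi(x)$. Hence $\partial\psi(x)$ is a single point in the first case, and the segment between the two traces in the second.

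Up to an $\mathcal H^{N-1}$-null set, $Z$ is therefore the set of jump points with jump at least $\eta$. In particular, $Z$ is countably rectifiable and has locally finite $\mathcal H^{N-1}$-measure. Since convexity is local, we may shrink $D$ and assume that $\mathcal H^{N-1}(Z)<\infty$.

Fix a unit vector $e$. For $y\in e^\perp$, let $j(y)$ be the number of points of $Z$ on the line $y+\mathbb Re$. By the area formula, $j$ is integrable. When $j(y)$ is finite, $w$ is convex on each of the $j(y)+1$ complementary intervals of this line in $D$. Its derivative along the line thus has total variation at most $4L(j(y)+1)$. Hence $\partial_e^2w$ is a finite measure. By polarization, $\nabla w$ is BV.

On $D\setminus Z$ we have $\nabla^2w\ge0$. On $Z$, the derivative of a BV map is $(\text{jump})\otimes\mathbf n\,\mathcal H^{N-1}$, where $\mathbf n$ is the unit normal of $Z$. Since Hessians are symmetric,
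$$\nabla^2w\llcorner Z=a\,\mathbf n\otimes\mathbf n\,\mathcal H^{N-1}\llcorner Z,\qquad\nabla^2\psi\llcorner Z=b\,\mathbf n\otimes\mathbf n\,\mathcal H^{N-1}\llcorner Z,$$
with $|a|\le2L$ and $b\ge\eta$. Thus $\nabla^2(w+(2L/\eta)\psi)\ge0$ on all of $D$. ∎

### 5.4. Proof of Proposition 11 in case (b)

Write $A$ near $a_0$ as the graph of $g$ over a small ball $D\subset\mathbb R^{n-1}$, and regard $u$ as a Lipschitz function on $D$. Put
$$\Delta_hu(x)=u(x+h)+u(x-h)-2u(x).$$
Choose $\psi=g+C_0|x|^2$ so that $\psi-|x|^2$ is convex. Then
$$|\Delta_hg|+|h|^2\le C_1\,\Delta_h\psi.\tag{10}$$
Let $Z=\{x:\operatorname{diam}\partial\psi(x)\ge1/2\}$. We show that there is one constant $M$ for which $u+M\psi$ is locally convex on $D\setminus Z$.

Fix $x_0\in D\setminus Z$. On some ball about $x_0$, any two gradients of $g$ differ by less than $1/2$. The same then holds for the upward unit normals of the graph.

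Let $x$ be a point close to $x_0$ at which $g$ and $u$ are differentiable. Let $\mathbf n$ be the upward unit normal at $o=(x,g(x))$, and let $^\top$ denote orthogonal projection onto $\mathbf n^\perp$.

For each unit vector $e\perp\mathbf n$, the vector $(\mathbf n+e)/\sqrt2$ has inner product at least $1/\sqrt2-1/2>0$ with all normals over the ball. So the Lipschitz function $(x',y)\mapsto y-g(x')$ increases in this direction there. Hence this vector is admissible over the concentric ball of half the radius.

Let $c$ be a shortest path of small length $\ell$ from $o$ to a point $a$, and put $R=a-o-\ell c'(0+)$. Since $g$ is differentiable at $x$, we have $c'(0+)\perp\mathbf n$. Lemma 10 gives $(\mathbf n+e)\cdot R\ge-\ell^2/r$. Choosing $e$ opposite to $R^\top$, we obtain
$$|R^\top|\le\mathbf n\cdot(a-o)+\ell^2/r.\tag{11}$$

Apply this to the points $a_\pm=(x\pm h,g(x\pm h))$, for small $h$. Denote the corresponding paths, lengths and remainders by $c_\pm$, $\ell_\pm$ and $R_\pm$. We have $\ell_\pm\le K'|h|$ and $a_++a_--2o=\Delta_hg(x)\,e_n$. The vector
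$$T=\ell_+c_+'(0+)+\ell_-c_-'(0+)=\Delta_hg(x)\,e_n^\top-R_+^\top-R_-^\top$$
therefore satisfies, by (11),
$$|T|\le2|\Delta_hg(x)|+2K'^2|h|^2/r.$$

Now use the semiconvexity of $u$ along $c_\pm$, its differentiability at $x$, and (10):
$$\Delta_hu(x)\ge-\operatorname{Lip}(u)\,|T|-\tfrac C2(\ell_+^2+\ell_-^2)\ge-M\,\Delta_h\psi(x).$$
The permitted sizes of $|x-x_0|$ and $|h|$ depend on $x_0$, but $M$ does not. By continuity, the inequality holds for all $x$ near $x_0$. So $u+M\psi$ is convex near $x_0$.

By Lemma 12, $u+M'\psi$ is convex on $D$ for some $M'$. Thus $u$ is a difference of Lipschitz convex functions on $D$. These extend to convex functions on $\mathbb R^{n-1}$, and hence to convex functions on $\mathbb R^n$ independent of the last coordinate. ∎

### 5.5. Conclusion

In case (a), §5.2 shows that $A$ agrees locally with a compact set of positive reach. In case (b), it agrees locally with the graph of a DC function over a closed ball, which is WDC by Lemma 9. So all sets in $\mathcal S$ are locally WDC.

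Let $f:U\to V$ be as in Theorem 1, and let $a_0\in U$. By Lemma 10, there is a basis $v_1,\dots,v_m$ of $\mathbb R^m$ such that each function $y\mapsto v_i\cdot y$ is geodesically semiconvex on $B$ near $f(a_0)$. Then each $v_i\cdot f$ is geodesically semiconvex on $A$ near $a_0$. By Proposition 11, $f$ is DC. This proves Theorem 3.

The same argument applies to $f^{-1}$, so Theorem 2 now gives Theorem 1. ∎

## 6. Consequences

**Corollary 13 (Weyl's tube theorem for positive reach).** *If two compact sets in $\mathbb R^n$ of reach greater than $\rho$ are intrinsically isometric, their $\rho$-neighbourhoods have the same volume.*

*Proof.* By Federer's Steiner formula, the volume is $\sum_k\omega_{n-k}\rho^{n-k}V_k$. Apply Theorem 1. ∎

**Corollary 14 (Theorema Egregium for convex hypersurfaces).** *Let $K,K'\subset\mathbb R^n$ be convex bodies with interior points. Let $f:U\to V$ be an intrinsic isometry between open subsets of their boundaries. If $0\le k\le n-1$ and $n-1-k$ is even, then $C_k(K,E)=C_k(K',f(E))$ for all Borel sets $E\subset U$.*

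*Proof.* By Theorem 1, it suffices to show that $C_k(\partial K,\cdot)=2C_k(K,\cdot)$ for these $k$. For smooth $K$ this is classical: the two unit normals contribute with signs $1$ and $(-1)^{n-1-k}$.

In general, place the origin in the interior of $K$ and approximate $K$ by smooth convex bodies $K_j$ with gauge functions $g_j$. The functions
$$(g_j-1)_+\qquad\text{and}\qquad|g_j-1|=2(g_j-1)_+-(g_j-1)$$
are auras for $K_j$ and $\partial K_j$. They satisfy (1) uniformly in $j$, because $\xi\cdot x=g_j(x)$ for $\xi\in\partial g_j(x)$. By Lemma 6(iii), the identity passes to the limit. ∎

The parity condition cannot simply be dropped: rolling a flat piece onto a cylinder changes $C_{n-2}$.

**Corollary 15 (Gromov–Hausdorff continuity).** *Let $A_j\subset\mathbb R^n$ be compact connected sets of reach at least $r>0$. Suppose that, with their inner metrics, they converge in the Gromov–Hausdorff sense to a compact space $X$. Then each sequence $V_k(A_j)$ converges, and its limit depends only on $X$.*

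*Proof.* After translations, the sets lie in a fixed ball. Every subsequence has a further subsequence converging in the Hausdorff metric to a compact connected set $A$. By [Fe59, 4.13 and 5.9], $A$ has reach at least $r$, and $V_k(A_j)\to V_k(A)$ along this subsequence.

The nearest point projections between $A_j$ and $A$ move points by $o(1)$ and multiply lengths by at most $1+o(1)$. In all these sets, points with $|a-b|\le r$ have inner distance at most $2|a-b|$. So the inner metrics converge, and $A$ is isometric to $X$. By Theorem 1, $V_k(A)$ is determined by $X$. ∎
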